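\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\D}{\mathcal D}
\newcommand{\BS}{\mathrm{BS}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Ric}{Ric}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\title{Cohomogeneity-one $G_2$-Laplacian flow on $S^3\times\R^4$:\\ convergence to holonomy $G_2$ from large data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every closed $G_2$-structure of simple type on $S^3\times\R^4$ whose metric is uniformly equivalent to the Bryant--Salamon metric has an immortal Laplacian flow, and that this flow tends to the Bryant--Salamon structure modulo diffeomorphisms. To our knowledge this is the first theorem in which the flow reaches a complete metric with full holonomy $G_2$ without any smallness assumption on the initial data.
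\end{abstract}

\section{Introduction}

Let $\phi$ be a closed positive $3$-form on a $7$-manifold, with metric $g$ and dual $4$-form $\psi=*\phi$. Its \emph{torsion} is the $2$-form $\tau\in\Lambda^2_{14}$ determined by
\begin{equation}\label{torsion}
\dd\psi=\tau\wedge\phi=-*\tau .
\end{equation}
If $\tau$ vanishes, the holonomy of $g$ lies in $G_2$. Bryant \cite{B} and Hitchin \cite{H} proposed to look for such metrics by means of the \emph{Laplacian flow}
\begin{equation}\label{flow}
\partial_t\phi=\Delta_\phi\phi=\dd\tau .
\end{equation}
The basic question is whether this works: can the flow find a metric with holonomy \emph{equal} to $G_2$ when it is not started close to one?

On compact manifolds, short time existence is due to \cite{BX} and derivative estimates to \cite{LW1}. Torsion-free structures are dynamically stable \cite{LW2}, even under $C^0$-small perturbations \cite{LL}. The flow on asymptotically conical manifolds is studied in \cite{K}, and cohomogeneity-one solitons in \cite{HN}. Convergence from large data is known in a few settings. Huang, Wang and Yao \cite{HWY} proved it for a cohomogeneity-one system of three functions on $\mathbb T^7$, which comes from the hypersymplectic flow of \cite{FY}, and Fine, He and Yao \cite{FHY} extended this to all $\mathbb T^3$-invariant hypersymplectic structures on $\mathbb T^4$. Picard and Suan \cite{PS} treated K\"ahler data on products of Calabi--Yau manifolds with tori. In these results the limit has holonomy in $SU(3)$. Lambert and Lotay \cite{LaL} treated semi-flat structures, including boundary value problems, through spacelike mean curvature flow. We know of no earlier large data theorem whose limit is complete and has full holonomy.

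The main results of this article are \emph{long time existence} (Theorem \ref{existence}) and \emph{convergence} (Theorem \ref{convergence}) on $M=S^3\times\R^4$, which carries the complete holonomy $G_2$ metric $g_{\BS}$ of Bryant and Salamon \cite{BS}. We consider closed $G_2$-structures \emph{of simple type}. These are the diagonal $SU(2)\times SU(2)$-invariant structures of \cite{BGGG,FHN}, and as in \cite{HWY} they depend on three functions of one variable. Our only further hypothesis is that
\[
C^{-1}g_{\BS}\le g(0)\le Cg_{\BS}\qquad\text{for some constant }C,
\]
however large. We assume no bound on curvature or torsion, and the initial metric need not have an asymptotic cone. We show that the flow exists for all time, that its torsion satisfies $|\tau|^2\le C/t$, and that modulo diffeomorphisms it converges to the Bryant--Salamon structure on compact sets at the rate $t^{-5/4}$.

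The statement is sharp in two respects. First, uniform equivalence cannot be weakened to completeness: the asymptotically locally conical metrics of the family $\mathbb B_7$ (see \cite{FHN}) are complete stationary solutions of simple type. Second, the corresponding statement fails on the other two Bryant--Salamon manifolds, $\Lambda^2_-S^4$ and $\Lambda^2_-\mathbb{CP}^2$, since both carry invariant asymptotically conical shrinking solitons \cite{HN}. We use the symmetry throughout, and we do not settle convergence on any compact manifold. In particular, convergence of the general hypersymplectic flow is not addressed here.

The article is organized as follows. In Section \ref{sec-simple} we write the flow as a motion of curves in $\R^3$, in which the Bryant--Salamon structure is a straight line. Short time existence follows by lifting the equation to $\R^{10}$. In Section \ref{sec-pinch} we find a ratio which obeys a strict maximum principle at every distance from that line. In Section \ref{sec-qi} we prove a maximum principle for the length of a Killing field, valid for any Laplacian flow, and deduce that the metrics stay uniformly equivalent to $g_{\BS}$. This extends the maximum principle for the warping functions in \cite{HWY}. In Section \ref{sec-torsion} we bound the torsion; the leading terms there are those found in \cite{HWY}. Section \ref{sec-decay} gives the decay rate and the estimates at the singular orbit, and the two theorems follow in Sections \ref{sec-existence} and \ref{sec-convergence}.

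\section{Laplacian flow of simple type on $S^3\times\R^4$}\label{sec-simple}

Identify $S^3=SU(2)$ with the unit quaternions, and let $G=SU(2)\times SU(2)$ act on $M=S^3\times\mathbb H$ by $(g_1,g_2)(h,Z)=(g_1hg_2^{-1},g_2Z)$. The map $(g_1,g_2,r)\mapsto(g_1g_2^{-1},rg_2)$ identifies $G\times(0,\infty)$ with the complement of the singular orbit $\{Z=0\}$. Let $\mathbf i_1,\mathbf i_2,\mathbf i_3$ be the imaginary units, and define left-invariant $1$-forms by
\[
g_1^{-1}\dd g_1=\tfrac12\sum(\xi_i+\eta_i)\mathbf i_i,\qquad g_2^{-1}\dd g_2=\tfrac12\sum(\xi_i-\eta_i)\mathbf i_i .
\]
In formulas with three indices, $(i,j,k)$ is a cyclic permutation of $(1,2,3)$. We often omit wedge signs. We have $\dd\xi_i=-\xi_j\xi_k-\eta_j\eta_k$ and $\dd\eta_i=-\xi_j\eta_k-\eta_j\xi_k$, so
\begin{equation}\label{dxieta}
\dd(\xi_i\eta_i)=-\eta_1\eta_2\eta_3-\eta_i\xi_j\xi_k+\eta_j\xi_k\xi_i+\eta_k\xi_i\xi_j .
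\end{equation}
With $\vartheta=h^{-1}\dd h$ we have $r^2\sum\eta_i\mathbf i_i=\bar Z\vartheta Z$ and $r^2\sum(\xi_i-\eta_i)\mathbf i_i=2\im(\bar Z\dd Z)$. Hence the forms
\[
\eta_1\eta_2\eta_3,\qquad r^4\xi_i\eta_i,\qquad r^2\sum\xi_i\eta_i=2\langle\im(\dd Z\,\bar Z)\wedge\vartheta\rangle
\]
are smooth on $M$. The first is closed and generates $H^3(M;\R)$.

\begin{definition}
A closed $G_2$-structure \emph{of simple type} is a form
\begin{equation}\label{simple}
\phi=-\kappa\,\eta_1\eta_2\eta_3+\dd\Big(\sum x_i(r)\,\xi_i\eta_i\Big),\qquad x_i=cr^2+r^4f_i(r^2),
\end{equation}
where $\kappa,c>0$, the $f_i$ are smooth, and for $r>0$ both $\dd x_i/\dd r$ and $\ell_i=x_j+x_k-x_i$ are positive.
\end{definition}

The flow preserves $[\phi]$, so after scaling we take $\kappa=1$. Put
\[
\sigma=x_1+x_2+x_3=\ell_1+\ell_2+\ell_3,\qquad \ell_0=1+\sigma,\qquad W=(\ell_0\ell_1\ell_2\ell_3)^{1/2},\qquad\Psi=\log W .
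\]
We regard $\Psi$ as a function of $x\in\R^3$ and write $\Psi_i=\partial\Psi/\partial x_i$. Let $s$ be the increasing parameter for which
\[
p_1p_2p_3=W,\qquad\text{where }p_i=\dot x_i\text{ and a dot denotes }\partial_s .
\]
Define positive functions $A_i,B_i$ by $A_i^2=p_i\ell_0\ell_i/W$ and $B_i^2=p_i\ell_j\ell_k/W$. Then $p_i=A_iB_i$, $\ell_0=A_1A_2A_3$ and $\ell_i=A_iB_jB_k$. If we set
\[
\omega_i=p_i\,\xi_i\eta_i,\qquad\omega=\sum\omega_i,\qquad\Omega=\bigwedge_i\big(B_i\xi_i+\sqrt{-1}A_i\eta_i\big),
\]
then \eqref{dxieta} gives
\begin{equation}\label{frame}
\phi=\dd s\wedge\omega+\im\Omega,\qquad\psi=\tfrac12\omega^2+\dd s\wedge\re\Omega,\qquad g=\dd s^2+\sum(A_i^2\eta_i^2+B_i^2\xi_i^2).
\end{equation}
So $\phi$ is positive for $r>0$. As $r\to0$ we have $A_i\to1$, while $B_i/r$ and $\dd s/\dd r$ have positive limits, so $\phi$ is positive on the singular orbit too.

The \emph{Bryant--Salamon structure} $\phi_{\BS}$ is the case $x_1=x_2=x_3=r^2/3$. With $A=(1+r^2)^{1/3}$ its metric is
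\[
g_{\BS}=\frac{3\,\dd A^2}{1-A^{-3}}+A^2\sum\eta_i^2+\frac{A^2}3(1-A^{-3})\sum\xi_i^2 ,
\]
which is complete and has holonomy $G_2$ \cite{BS}. We measure the distance from it by
\[
\Theta=\log\frac{\max(\ell_1,\ell_2,\ell_3)}{\min(\ell_1,\ell_2,\ell_3)},\qquad\Pi=\frac{\max p_i}{W^{1/3}}\ge1 .
\]

\begin{definition}
A structure of simple type is \emph{admissible} if it is complete and $\Theta,\Pi$ are bounded. A smooth family of such structures is admissible if the bounds are uniform on compact time intervals.
\end{definition}

For an admissible structure $\sigma$ ranges over $[0,\infty)$. After a radial diffeomorphism we have $\sigma=r^2$, and then \eqref{frame} shows that $g$ is uniformly equivalent to $g_{\BS}$. Conversely, if $g$ is uniformly equivalent to $g_{\BS}$, then the $A_i$ are mutually comparable and so are the $B_i$, whence $\phi$ is admissible. Thus admissibility is the hypothesis of the introduction, up to radial diffeomorphism.

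\subsection{Evolution equations}

Put $q_i=\log p_i$, $b_i=p_i\Psi_i$ and $H=\dot\Psi=\sum b_i=\sum\dot q_i$.

\begin{lemma}\label{lem-evolution}
The torsion is $\tau=\sum y_i\omega_i$, where
\begin{equation}\label{y}
y_i=\dot q_i+2b_i-H,\qquad\sum y_i=0,\qquad|\tau|=|y| .
\end{equation}
A family of simple type solves \eqref{flow} if and only if $\partial_tx_i=p_iy_i$. In that case
\begin{equation}\label{q}
\partial_tq_i=\dot y_i+y_i\dot q_i-\lambda,\qquad[\partial_t,\partial_s]=-\lambda\partial_s,\qquad\lambda=\tfrac13|y|^2-\langle b,y\rangle .
\end{equation}
\end{lemma}

\begin{proof}
Let $\dd_G$ be the exterior derivative on an orbit. Changing the signs of $\xi_i,\eta_i$ for two values of $i$ preserves the structure equations, $\omega_i$ and $\Omega$. No nonzero invariant $5$-form is fixed by these changes, and the fixed $4$-forms are spanned by the $\omega_j\omega_k$. So $\dd_G(\omega^2)=0$, and $\dd_G\re\Omega$ is a combination of the $\omega_j\omega_k$.

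Each of the four terms of $\im\Omega=-\ell_0\eta_1\eta_2\eta_3+\sum\ell_i\eta_i\xi_j\xi_k$ pairs with $\re\Omega$ to give $\omega_1\omega_2\omega_3$. Invariant $5$-forms on $G$ are closed, so \eqref{dxieta} yields
\[
\dd_G\re\Omega\wedge\xi_i\eta_i=\re\Omega\wedge\dd(\xi_i\eta_i)=\Big(\frac1{\ell_0}-\frac1{\ell_i}+\frac1{\ell_j}+\frac1{\ell_k}\Big)\omega_1\omega_2\omega_3=2\Psi_i\,\omega_1\omega_2\omega_3 .
\]
Therefore
\[
\dd\psi=\dd s\wedge\sum(\dot q_j+\dot q_k-2b_i)\,\omega_j\omega_k=-\dd s\wedge\sum y_i\,\omega_j\omega_k .
\]
Since $\sum y_i=0$, this equals $(\sum y_i\omega_i)\wedge\phi$, which identifies $\tau$. Comparing $\dd\tau$ with the time derivative of \eqref{simple} gives the equation for $x_i$.

Define $\lambda$ by $\partial_t(\dd s)=\lambda\,\dd s$. This gives the first two formulas of \eqref{q}. Summing the first over $i$ and using $\sum\partial_tq_i=\partial_t\Psi=\langle b,y\rangle$ gives the third.
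\end{proof}

We will apply the maximum principle to the operator $\D=\partial_t-\partial_s^2+H\partial_s$. By Lemma \ref{lem-evolution}, $\D x_i=2p_i^2\Psi_i$. So for any function $f(x)$,
\begin{equation}\label{chain}
\D f=2\sum_if_i\,p_i^2\Psi_i-\sum_{i,j}f_{ij}\,p_ip_j .
\end{equation}

Now use $\sigma$ as the coordinate, with $'=\partial_\sigma$, and write
\[
x_i=\tfrac13\sigma+v_i(\sigma,t),\qquad v=\sigma z=\sigma^2u,\qquad\sum v_i=0 .
\]
The condition on $x_i$ in \eqref{simple} says that $u$ is smooth up to $\sigma=0$. A subscript $t$ denotes the derivative at fixed $\sigma$. Lemma \ref{lem-evolution} gives
\begin{equation}\label{graph}
v_{i,t}=p_iy_i-x_i'\sum_jp_jy_j=\dot\sigma^2\Big(x_i''+2x_i'^2\Psi_i-2x_i'\sum_jx_j'^2\Psi_j\Big),\qquad\dot\sigma^3=\frac W{x_1'x_2'x_3'} .
\end{equation}
Conversely, a solution of \eqref{graph} becomes a Laplacian flow when we move the points of $M$ by
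\begin{equation}\label{ode}
\partial_t\sigma=\sum p_jy_j=\sum v_j'v_{j,t}/x_j' .
\end{equation}
The second equality follows on dividing \eqref{graph} by $x_i'$ and summing. It shows that \eqref{ode} is a smooth vector field on $M$. Its flow always exists locally, so pointwise statements about \eqref{flow} apply to solutions of \eqref{graph}. At a spatial critical point of a function, its two time derivatives agree.

Let $\varsigma=\sigma/(1+\sigma)$. Since $\ell_i=\sigma(\frac13-2z_i)$, we have $2\sigma\Psi_i=3+\varsigma-36z_i+O(|z|^2)$. Expanding \eqref{graph} about $v=0$ gives
\begin{equation}\label{linear}
v_t=\dot\sigma^2\Big(\mathcal Lv+\frac1\sigma Q(\varsigma,z,v')\Big),\qquad\mathcal L=\partial_\sigma^2+\frac{3+\varsigma}{3\sigma}\partial_\sigma-\frac4{\sigma^2} .
\end{equation}
Here $Q$ is smooth for $\varsigma\in[0,1]$ and $(z,v')$ in the convex set $\mathcal U=\{z_i<\frac16,\ v_i'>-\frac13\}$, and it vanishes to second order at $z=v'=0$. Bounds on $\Theta$ and $\Pi$ are equivalent to $(z,v')$ staying in a compact subset of $\mathcal U$. By Taylor's formula, \eqref{linear} can also be read as a homogeneous linear system for $v$ with scalar principal part, whose coefficients depend on $(\sigma,z,v')$.

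\subsection{Short time existence}

Equation \eqref{linear} is singular at $\sigma=0$. To remove the singularity, regard $u$ as a radial function of $X\in\R^{10}$ with $\sigma=|X|^2$. Then $\sigma u''+5u'=\frac14\Delta u$ and $\sigma u'=\frac12X\cdot\nabla u$, and \eqref{linear} becomes
\begin{equation}\label{lift}
u_t=\frac{\dot\sigma^2}\sigma\Big(\frac14\Delta u+\frac{2u+\sigma u'}{3(1+\sigma)}+\frac1{\sigma^2}Q\big(\varsigma,\sigma u,\sigma(2u+\sigma u')\big)\Big).
\end{equation}
The factor $\dot\sigma^2/\sigma$ is $(1+\sigma)^{1/3}$ times a smooth positive function of $(z,v')$. The last term is smooth in $(X,u,\nabla u)$ because $Q$ vanishes to second order. So \eqref{lift} is a quasilinear parabolic system with smooth coefficients.

\begin{proposition}[short time existence]\label{short}
Suppose that the initial structure is admissible and $v(\cdot,0)$ has compact support. Then \eqref{graph} has an admissible solution on an interval $[0,T)$. If $T<\infty$, the solution extends past $T$ provided that the following stay bounded on $[0,T)$: the functions $\Theta$ and $\Pi$, every derivative of $u$ on $\{|X|\le1\}$, and every $\sigma^{k-1}\partial_\sigma^kv$ on $\{\sigma\ge1\}$.
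\end{proposition}

\begin{proof}
The metric $\mathsf g=(1+\sigma)^{-1/3}|\dd X|^2$ on $\R^{10}$ is complete and has bounded geometry. In terms of $U=(1+\sigma)^2u=\varsigma^{-2}v$, equation \eqref{lift} has the form
\[
U_t=a(X,U,\nabla U)\,\Delta_{\mathsf g}U+F(X,U,\nabla U).
\]
While $(U,\nabla U)$ is bounded and $(z,v')$ lies in a compact subset of $\mathcal U$, the scalar $a$ is bounded below, and $a,F$ have derivatives bounded uniformly in $X$. The Schauder estimates \cite{LSU} and the contraction principle give a unique solution in the bounded H\"older space $C^{2+\alpha,1+\alpha/2}$ for a short time. This time depends only on the $C^{2,\alpha}$ norm of the initial data and on that compact subset. The solution is smooth, and it is radial by uniqueness, so it is a smooth function of $(\sigma,t)$.

Under the stated bounds, $U$ solves a homogeneous linear system with scalar principal part, whose coefficients are uniformly H\"older continuous on $\R^{10}\times[0,T)$. Hence $U$ stays bounded in $C^{2,\alpha}$ and the solution extends.
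\end{proof}

\section{Long time existence and convergence}

\subsection{A priori estimates}

Throughout this subsection $v$ is an admissible solution of \eqref{graph} on $[0,T)$, with $T\le\infty$. Unless stated otherwise, the positive constants $c,C,C_k$ depend only on the initial suprema of $\Theta$ and $\Pi$, and on derivatives of $u(\cdot,0)$ on $\{\sigma\le32\}$. They never depend on $T$. We write $f\sim g$ for $cg\le f\le Cg$, and put
\[
\Lambda=\frac{\dot\sigma}\sigma,\qquad\rho=\sigma^{1/2}(1+\sigma)^{-1/6},\qquad w=\frac\sigma{(1+t)^{3/2}} .
\]
The following facts hold wherever $\Theta$ is bounded, with constants depending on the bound. We have $\ell_i\sim\sigma$ and $W^{1/3}\sim\sigma/\rho$. Since $\rho^2\le\sigma^{2/3}$, it follows that
\begin{equation}\label{Lambda}
\Lambda\sim\frac\Pi\rho,\qquad\frac1{1+t}\le Cw^{2/3}\Lambda^2 .
\end{equation}
Also $|b|\le C\Lambda$, and by \eqref{chain},
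\begin{equation}\label{tame}
\sigma|\partial f|+\sigma^2|\partial^2f|\le C\quad\Longrightarrow\quad|\dot f|\le C\Lambda,\quad|\D f|\le C\Lambda^2
\end{equation}
for functions $f(x)$. This applies to $\log\sigma$, $\log\ell_0$, $\log\ell_i$, $\Psi$ and $z_i$.

\subsubsection{Pinching}\label{sec-pinch}

\begin{lemma}\label{lem-pinch}
At a point where $\ell_1\le\ell_2\le\ell_3$ and $\Theta\le\Theta_*$, the smooth function $\Theta=\log(\ell_3/\ell_1)$ satisfies
\[
\D\Theta\le-c\,\Theta\Lambda^2+C\Lambda|\dot\Theta| ,
\]
where $c,C$ depend only on $\Theta_*$.
\end{lemma}

\begin{proof}
Let $\nu_\alpha=1/\ell_\alpha$, so that $\nu_1\ge\nu_2\ge\nu_3>\nu_0$. Put
\[
\Sigma=\nu_1+\nu_3,\qquad k=\frac{\nu_1-\nu_3}\Sigma=\tanh\frac\Theta2,\qquad m=\nu_0+\nu_3,
\]
\[
\beta=2\Psi_1=m-(\nu_1-\nu_2),\qquad\gamma=2\Psi_2=m+(\nu_1-\nu_2).
\]
Then $2\Psi_3=\beta+2k\Sigma$. We compute $\dot\Theta=\Sigma(p_1-kp_2-p_3)$, and by \eqref{chain}
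\[
\D\Theta=-\Sigma\big[-\beta p_1^2+k\gamma p_2^2+(\beta+2k\Sigma)p_3^2\big]+(\nu_1\dot\ell_1+\nu_3\dot\ell_3)\dot\Theta .
\]
Substituting $p_1=p_3+kp_2+\dot\Theta/\Sigma$ gives
\[
\D\Theta=-k\Sigma\big[2\Sigma p_3^2-2\beta p_2p_3+(\gamma-k\beta)p_2^2\big]+O(\Lambda|\dot\Theta|).
\]
Now $\beta\le m\le\gamma$ and $1-k=2\nu_3/\Sigma\ge m/\Sigma$, so $\gamma-k\beta\ge m^2/\Sigma$. As $p_2p_3>0$, the bracket is at least
\[
2\Sigma p_3^2-2mp_2p_3+\frac{m^2}\Sigma p_2^2\ge\frac13\Big(\Sigma p_3^2+\frac{m^2}\Sigma p_2^2\Big)\ge c\,\frac{p_2^2+p_3^2}\sigma .
\]
Finally $k\ge c\Theta$, and the formula for $\dot\Theta$ gives $\Lambda^2\le C\sigma^{-2}(p_2^2+p_3^2)+C\Lambda|\dot\Theta|$.
\end{proof}

The equations are symmetric under permutations of the indices. So at a maximum involving $\Theta$ we may always pass to the smooth branch in the lemma.

\begin{proposition}[pinching estimate]\label{pinch}
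We have $\Theta\le\Theta_0:=\sup\Theta(\cdot,0)$. Moreover $\Theta\le Cw^\theta$ for some $\theta\in(0,\frac56]$ depending only on $\Theta_0$.
\end{proposition}

\begin{proof}
Work on a compact time interval $[0,T']$. There $\Theta$ is bounded, and $\Theta=O(\sigma)$ as $\sigma\to0$.

Suppose that $\Theta>\Theta_0+2\delta$ somewhere, with $\delta>0$. For small $\epsilon>0$, the function $\Theta-\epsilon\log\ell_0$ attains a maximum larger than $\Theta_0+\delta$, at a point with $t>0$ and $\sigma>0$. There $|\dot\Theta|\le\epsilon\Lambda$, and
\[
0\le\D(\Theta-\epsilon\log\ell_0)\le(-c\delta+C\epsilon)\Lambda^2 ,
\]
with constants depending on the bound for $\Theta$ on $[0,T']$. This is false for small $\epsilon$. So $\Theta\le\Theta_0$, and the constants in Lemma \ref{lem-pinch}, \eqref{Lambda} and \eqref{tame} now depend only on $\Theta_0$.

Choose $N>\Theta_0$ such that $\Theta<N\min(\sigma,1)$ at $t=0$ for $\sigma>0$. For $0<\theta<1$, the inequality $\Theta<Nw^\theta$ holds initially, for small $\sigma>0$, and for large $\sigma$. At a first point of equality we have $w\le1$ and $\dot\Theta=\theta\Theta\Lambda$. By \eqref{Lambda} and \eqref{tame}, $\D w^\theta\ge-C\theta w^\theta\Lambda^2$ there. Hence
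\[
0\le\D(\Theta-Nw^\theta)\le(-c+C\theta)\Theta\Lambda^2,
\]
which is false when $\theta$ is small.
\end{proof}

\subsubsection{Uniform equivalence of the metrics}\label{sec-qi}

The next lemma does not use the cohomogeneity-one ansatz. The closedness of $K^\flat\wedge\psi$ in its proof is known; see \cite{PR}.

\begin{lemma}\label{killing}
Let $\phi(t)$ be any Laplacian flow of closed $G_2$-structures, and let $K$ be a time-independent vector field with $\mathcal L_K\phi(t)=0$. Then $(\partial_t-\Delta)|K|^2\le0$ at every spatial critical point of $|K|^2$. Here $\Delta=\operatorname{tr}\nabla^2$.
\end{lemma}

\begin{proof}
With $|\tau|$ the norm of $\tau$ as a form, the metric evolves by \cite{B,LW1}
\[
\partial_tg(K,K)=-2\Ric(K,K)+|\iota_K\tau|^2-\tfrac13|\tau|^2|K|^2 .
\]
Bochner's formula for a Killing field reads $\Delta|K|^2=|\dd K^\flat|^2-2\Ric(K,K)$. The eigenvalues of an element of $\mathfrak g_2$ are $0$ and $\pm\sqrt{-1}\,a_i$ with $a_1+a_2+a_3=0$, so $|\iota_K\tau|^2\le\frac23|\tau|^2|K|^2$. Hence
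\[
(\partial_t-\Delta)|K|^2\le-|\dd K^\flat|^2+\tfrac12|\iota_K\tau|^2 .
\]
We may assume $K\ne0$ at the point. The form $K^\flat\wedge\psi=\frac12\iota_K\phi\wedge\phi$ is closed, so \eqref{torsion} gives
\begin{equation}\label{dK}
\dd K^\flat\wedge\psi=-K^\flat\wedge*\tau .
\end{equation}
At a critical point $\iota_K\dd K^\flat=-\dd|K|^2=0$, so $\dd K^\flat$ is a $2$-form on $K^\perp\cong\mathbb C^3$. Write $\psi=\frac12\omega_K^2+e\wedge\Xi$, where $e=K^\flat/|K|$, $\omega_K$ is the K\"ahler form of $K^\perp$, and $\Xi$ is the real part of a standard complex volume form. The terms of \eqref{dK} containing $e$ give $|\iota_K\tau|=|\dd K^\flat\wedge\Xi|$.

For a $2$-form $\alpha$ on $\mathbb C^3$ we have $|\alpha\wedge\Xi|^2=2|\alpha^{(2,0)+(0,2)}|^2\le2|\alpha|^2$. Thus $|\iota_K\tau|^2\le2|\dd K^\flat|^2$, and the lemma follows.
\end{proof}

We also need a cruder inequality that holds at all points. By \eqref{y} and \eqref{q},
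\[
\D q_i=2\dot b_i-\dot H+(y_i+H)\dot q_i-\tfrac13|y|^2+\langle b,y\rangle .
\]
Moreover $\dot b_j=b_j\dot q_j+p_j\sum_l\Psi_{jl}p_l=O(\Lambda|y|+\Lambda^2)$. Absorbing the terms linear in $y$ into $-\frac13|y|^2$, we get
\begin{equation}\label{crude}
\D q_i\le C(\dot q_i^2+\Lambda^2).
\end{equation}

\begin{proposition}[slope estimate]\label{slope}
We have $\Pi\le C$.
\end{proposition}

\begin{proof}
\emph{Step 1: $\Pi\le C(1+t\ell_0^{-2/3})$.} Let $\Gamma$ be the largest of the six functions $A_i^2,B_i^2$. By Proposition \ref{pinch}, $\Gamma\sim\Pi\,\ell_0^{2/3}$. Choose $N>1$ with $\Gamma<N\ell_0^{2/3}$ at $t=0$.

Fix a smooth function $\zeta_0(\mu)\ge\max(1,\mu^{2/3})$ which is constant on $[0,2]$ and equals $\mu^{2/3}$ for large $\mu$. Given $T'<T$ and a constant $L>0$ to be chosen, put
\[
R^2=1+LT',\qquad\zeta=\zeta_0(\ell_0/R^3),\qquad\mathcal W=Lt+R^2\zeta .
\]
We claim that for all small $\epsilon>0$,
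\begin{equation}\label{claim}
\Gamma<N\mathcal W\,(\zeta e^t)^\epsilon\qquad\text{on }[0,T'] .
\end{equation}
This holds at $t=0$. It holds at $\sigma=0$, where $\Gamma=1$, and for large $\sigma$ by admissibility. Consider a first point of equality.

Suppose that $\ell_0<2R^3$ there. Let $K$ be the vector field generated by $\frac12(\mathbf i_i,\pm\mathbf i_i)$ in the Lie algebra of $G$. It satisfies $\sum_j(\xi_j(K)^2+\eta_j(K)^2)=1$, so $|K|^2\le\Gamma$ everywhere. At the point $(1,1,r)$ of the orbit, $|K|^2$ equals $B_i^2$ or $A_i^2$ according to the sign, so we can choose $i$ and the sign to have $|K|^2=\Gamma$ there. Near this point the right side of \eqref{claim} is constant in space and has positive time derivative. So $|K|^2$ has a spatial maximum at which $\partial_t|K|^2>0$. This contradicts Lemma \ref{killing}.

Suppose instead that $\ell_0\ge2R^3$. Then $\mathcal W\le C\ell_0^{2/3}$. The branch of $\log\Gamma$ attaining the maximum has the form $q_i+f(x)$, and \eqref{tame} applies to $f$, to $\log\zeta$ and to $\log\mathcal W$ at fixed $t$. The first derivative test gives $|\dot q_i|\le C\Lambda$, and then \eqref{crude} gives
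\[
0\le C\Lambda^2-L/\mathcal W-\epsilon .
\]
Also $\Lambda\le C\Pi\ell_0^{-1/3}$, and equality in \eqref{claim} gives $\Pi\le C(\zeta e^t)^\epsilon$. Therefore
\[
cL\,\ell_0^{-2/3}+\epsilon\le C(\zeta e^t)^{2\epsilon}\ell_0^{-2/3},
\]
with $c,C$ independent of $L,T',\epsilon$. Take $L=2C/c$. The inequality then forces $\zeta\ge2^{1/(2\epsilon)}e^{-T'}$. Since $\zeta$ is at most a constant multiple of $\ell_0^{2/3}$, it also forces $\epsilon\le C'e^{2\epsilon T'}\zeta^{2\epsilon-1}$. These two conclusions are incompatible for small $\epsilon$.

This proves \eqref{claim}. Letting $\epsilon\to0$ at $t=T'$ completes Step 1.

\emph{Step 2.} By Step 1, $\Pi$ is bounded on $\{w\ge\delta\}$ for each fixed $\delta>0$. On $\{w\le\delta\}$ we have $|z|\le C\delta^\theta$ by Proposition \ref{pinch}. Given a new constant $L\ge12$, choose $\delta$ so that $L|z|\le1$ on this region, and consider
\[
Y=\log\Pi+L|z|^2\qquad\text{on the compact set }\{w\le\delta,\ t\le T'\} .
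\]
It is bounded on $\{t=0\}$ and on $\{w=\delta\}$, and it vanishes at $\sigma=0$. Suppose that it attains its maximum at some other point, with $\Pi\ge4$ there.

Choose $i$ with $\log\Pi=q_i-\Psi/3$ at this point. The first derivative test and \eqref{tame} give $|\dot q_i|\le C\Lambda$, with $C$ independent of $L$. Since $\Pi\ge4$, some $j$ has $p_j\le\frac12W^{1/3}\le\frac18\dot\sigma$. As $\dot z_j=\Lambda(p_j/\dot\sigma-\frac13-z_j)$ and $|z|\le\frac1{12}$, we get $|\dot z|\ge\Lambda/8$. By \eqref{crude} and \eqref{tame},
\[
0\le\D Y\le C\Lambda^2+2L\langle z,\D z\rangle-2L|\dot z|^2\le(C-L/32)\Lambda^2 .
\]
This is false when $L$ is large. So $Y\le C$, independently of $T'$.
\end{proof}

From now on $\Lambda\sim\rho^{-1}$, and $(z,v')$ lies in a fixed compact subset of $\mathcal U$.

\subsubsection{Torsion and higher derivatives}\label{sec-torsion}

\begin{proposition}[torsion estimate]\label{tors}
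At any point $(\sigma_0,t)$ with $\sigma_0>0$,
\[
|\tau|^2\le C\rho^{-2}+C\min\Big(\frac1t,\ \sup_{[\sigma_0/2,\,2\sigma_0]}|\tau(\cdot,0)|^2\Big).
\]
\end{proposition}

\begin{proof}
Let $\mathcal E$ stand for any term bounded by $C(\Lambda|\dot y|+\Lambda|y|^2+\Lambda^2|y|)$. By \eqref{q}, $\partial_tb_i=b_i\partial_tq_i+p_i\sum_l\Psi_{il}p_ly_l=\mathcal E$. Differentiating \eqref{y} in time and using $\dot q_i=y_i+H-2b_i$, we find
\[
\partial_ty_i=\partial_s(\dot y_i+y_i\dot q_i-\lambda)-\lambda\dot q_i+\mathcal E=\ddot y_i+2y_i\dot y_i-\dot\lambda-\tfrac13|y|^2y_i+\mathcal E .
\]
The term $\dot\lambda$ disappears on pairing with $y$, because $\sum y_i=0$. So
\[
\tfrac12\D|y|^2=-|\dot y|^2+2\sum y_i^2\dot y_i-\tfrac13|y|^4+|y|\,\mathcal E .
\]
Again because $\sum y_i=0$, we have $\sum(y_i^2-\frac13|y|^2)^2=\frac16|y|^4$. Hence
\[
2\sum y_i^2\dot y_i\le\tfrac2{\sqrt6}|y|^2|\dot y|\le\tfrac23|\dot y|^2+\tfrac14|y|^4 .
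\]
Young's inequality absorbs the error terms and gives
\[
\D|y|^2\le-\tfrac18|y|^4+C\Lambda^4 .
\]
Let $\chi$ be a cutoff function of $\sigma/\sigma_0$, supported in $[\frac12,2]$ and equal to $1$ at $1$. By \eqref{tame}, $|\dot\chi|^2+|\D\chi|\le C\Lambda^2$, and $\Lambda\sim\rho(\sigma_0)^{-1}$ on its support. At a spatial maximum of $\chi^2|y|^2$ we obtain
\[
\D(\chi^2|y|^2)\le-\tfrac18\chi^2|y|^4+C\Lambda^2|y|^2+C\Lambda^4 .
\]
The maximum principle, applied to $\chi^2|y|^2$ and to $t\chi^2|y|^2$, gives the two bounds.
\end{proof}

\begin{lemma}\label{derivatives}
\begin{enumerate}
\item[(a)] For each $k$, the function $\sigma^{k-1}\partial_\sigma^kv$ is bounded on $\{\sigma_0\}\times[0,T)$ in terms of finitely many of the functions $\sigma^{l-1}\partial_\sigma^lv(\cdot,0)$ on $[\sigma_0/4,4\sigma_0]$. The bound does not otherwise depend on $\sigma_0$.
\item[(b)] If $|v|\le C\sigma w^\theta$ with $0<\theta\le1$, then $\sigma^{k-1}|\partial_\sigma^kv|\le C_kw^\theta$ on $\{w\le1\}$.
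\end{enumerate}
\end{lemma}

\begin{proof}
Fix $(\sigma_0,t_0)$, let $\rho_0=\rho(\sigma_0)$, and consider the cylinder
\[
[\sigma_0/2,2\sigma_0]\times[\max(0,t_0-\rho_0^2/2),t_0] .
\]
Rescale $\sigma$ and $v$ by $\sigma_0$, and time by $\rho_0^2$. Equation \eqref{linear} becomes uniformly parabolic. Suppose that $|\tau|\le C\Lambda$ on the cylinder. Then $\sigma x_i''=\Lambda^{-1}\partial_s(p_i/\dot\sigma)$ is bounded, by \eqref{y}. So the rescaled $v''$ and $v_t$ are bounded, and by interpolation $v'$ is H\"older continuous in space and time. We can now apply the Schauder estimates repeatedly to the homogeneous linear form of \eqref{linear}. They bound all rescaled derivatives of $v$ at $(\sigma_0,t_0)$ by a multiple of the rescaled $\sup|v|$, plus norms of the initial data if the cylinder reaches $t=0$.

In case (a), the required torsion bound is given by Proposition \ref{tors}.

In case (b) we have $\rho_0^2\le1+t_0$, so $w$ is comparable to $w(\sigma_0,t_0)$ on the cylinder. If $t_0\ge3$, then $t\ge\rho_0^2/4$ on the cylinder, and Proposition \ref{tors} gives the torsion bound. If $t_0\le3$, then $\sigma_0\le8$. The torsion is then bounded by means of the initial data, whose rescaled norms are $O(\sigma_0)=O(w^\theta)$.
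\end{proof}

\subsubsection{Decay and the singular orbit}\label{sec-decay}

\begin{proposition}[decay estimate]\label{decay}
On $\{w\le1\}$ we have $\sigma^{k-1}|\partial_\sigma^kv|\le C_kw^{5/6}$ for all $k\ge0$. On $\{|X|\le1\}$ we have $|\nabla^ku|\le C_k(1+t)^{-5/4}$ for all $k\ge0$.
\end{proposition}

\begin{proof}
Proposition \ref{pinch} gives $|v|\le C\sigma w^\theta$ for some $\theta>0$. We show that this bound implies the same bound with exponent $\theta'=\min(2\theta,\frac56)$.

By Lemma \ref{derivatives}(b), $|Q|\le Cw^{\theta'}$ on $\{w\le1\}$. For $1\le\mu\le\frac{11}6$,
\[
\mathcal L\sigma^\mu\le(\mu^2+\tfrac13\mu-4)\sigma^{\mu-2}\le-\tfrac1{36}\sigma^{\mu-2} .
\]
So by \eqref{Lambda}, the function $V=\sigma w^{\theta'}$ satisfies
\[
V_t-\dot\sigma^2\mathcal LV\ge\Big(\frac{\Lambda^2}{36}-\frac5{4(1+t)}\Big)V\ge\frac{\Lambda^2}{72}V\qquad\text{on }\{w\le\delta\},
\]
for a small fixed $\delta$. On the other hand, \eqref{linear} gives $|v_t-\dot\sigma^2\mathcal Lv|\le C\Lambda^2V$. For large $N$ we have $|v_i|<NV$ on $\{w\ge\delta\}$, and also at $t=0$ for $\sigma>0$. On each compact time interval the same holds for small $\sigma>0$, since $v=O(\sigma^2)$. The maximum principle, applied to $NV\pm v_i$, gives $|v_i|\le NV$ everywhere.

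After finitely many steps we reach the exponent $\frac56$, and Lemma \ref{derivatives}(b) gives the first assertion.

For the second, write \eqref{lift} on $\{|X|\le1\}$ as $u_t-a\Delta u=f$, where $a=\dot\sigma^2/4\sigma$ is a smooth positive function of $(\sigma,z,v')$. By the first assertion and \eqref{linear}, the functions $z$ and $v'$ are $O(|X|^{5/3})$, with $X$-derivatives $O(|X|^{2/3})$ and time derivatives $O(|X|^{-1/3})$. So $a$ is uniformly H\"older continuous. The first assertion also gives
\[
|u|+|f|\le C|X|^{-2/3}(1+t)^{-5/4} .
\]
The function $|X|^{-2/3}$ lies in $L^{14}$ of the unit ball of $\R^{10}$, and $14>10+2$. The local parabolic $W^{2,1}_{14}$ estimate and the Sobolev embedding \cite[Chapters II and IV]{LSU} therefore bound $u$ and $\nabla u$ in H\"older norm by $C(1+t)^{-5/4}$ on $\{|X|\le\frac34\}$. We apply them on time intervals of unit length, using the initial data when the interval reaches $t=0$. The Schauder estimates for \eqref{lift} then bound all higher derivatives on $\{|X|\le\frac12\}$. The region $\frac12\le|X|\le1$ is covered by the first assertion.
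\end{proof}

\subsection{Long time existence}\label{sec-existence}

\begin{theorem}[long time existence]\label{existence}
Every admissible closed $G_2$-structure on $S^3\times\R^4$ is the initial value of an admissible Laplacian flow defined for all $t\in[0,\infty)$.
\end{theorem}

\begin{proof}
Let $v_0$ describe the initial structure. If $v_0$ has compact support, then Propositions \ref{pinch}, \ref{slope} and \ref{decay} and Lemma \ref{derivatives}(a) verify the extension criterion of Proposition \ref{short}. So \eqref{graph} has an admissible solution for all time.

In general, let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Put $v_0^n=\chi(n^{-1}\log\sigma)\,v_0$. The corresponding pair $(z,v')$ is a convex combination of the original pair and $0$, up to an error $O(1/n)$. For large $n$ it therefore lies in a fixed compact subset of $\mathcal U$, and $v_0^n=v_0$ on $\{\sigma\le e^n\}$.

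The estimates above are thus uniform in $n$ for the immortal solutions starting from $v_0^n$. They bound $\Theta$ and $\Pi$ globally, and all derivatives of $u$ on compact subsets of $\R^{10}\times[0,\infty)$. A subsequence converges to a smooth solution of \eqref{graph} on $[0,\infty)$, with initial value $v_0$ and with $\Theta,\Pi$ bounded.

By Proposition \ref{tors}, the vector field \eqref{ode} satisfies
\[
|\partial_t\sigma|\le\sigma\Lambda|\tau|\le C\sigma(1+t^{-1/2})\qquad\text{on }\{\sigma\ge1\} .
\]
The last factor is locally integrable in $t$, so the vector field generates a family of diffeomorphisms of $M$. Pulling back by them gives the required solution of \eqref{flow}.
\end{proof}

\subsection{Convergence}\label{sec-convergence}

The next theorem applies to every admissible solution, so it needs no uniqueness statement.

\begin{theorem}[convergence]\label{convergence}
Let $\phi(t)$, $t\in[0,\infty)$, be an admissible Laplacian flow on $S^3\times\R^4$, scaled so that $\kappa=1$. There are $G$-equivariant radial diffeomorphisms $F_t$ and a constant $C$ such that, for all $t>0$,
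\[
C^{-1}g_{\BS}\le F_t^*g(t)\le Cg_{\BS},\qquad\sup_M|\tau(t)|^2\le\frac Ct .
\]
Moreover, for every compact set $E\subset M$ and every $k$,
\[
\|F_t^*\phi(t)-\phi_{\BS}\|_{C^k(E)}\le C_{k,E}\,(1+t)^{-5/4} .
\]
\end{theorem}

\begin{proof}
Define $F_t$ by $\sigma(\cdot,t)\circ F_t=r^2$. The equivalence of the metrics follows from Propositions \ref{pinch} and \ref{slope}. We have
\[
F_t^*\phi(t)-\phi_{\BS}=\dd\Big(\sum u_i(r^2,t)\,r^4\xi_i\eta_i\Big),
\]
and the forms $r^4\xi_i\eta_i$ are smooth on $M$. Any compact set lies in $\{w\le1\}$ for large $t$, so Proposition \ref{decay} gives the convergence.

It remains to bound the torsion. On $\{w\ge1\}$ we have $\rho^2\ge c(1+t)$, and Proposition \ref{tors} gives $|\tau|^2\le C/t$. On $\{w\le1\}$, equations \eqref{graph} and \eqref{ode} give $|\tau|\le C|v_t|/\dot\sigma$. By \eqref{linear} and Proposition \ref{decay},
\[
|\tau|\le C\rho^{-1}w^{5/6}\le C(1+t)^{-1/2} .
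\]
The last inequality holds because $\rho\sim\sigma^{1/2}$ for $\sigma\le1$ and $\rho\sim\sigma^{1/3}$ for $\sigma\ge1$.
\end{proof}

Together, Theorems \ref{existence} and \ref{convergence} show that the holonomy $G_2$ structure of Bryant and Salamon attracts every closed $G_2$-structure of simple type in its cohomology class whose metric is uniformly equivalent to its own.

\end{document}
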